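\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\ex}{\mathfrak e}
\newcommand{\Ex}{\mathfrak E}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\title[Dimensional exponents for convex maxima]{Sharp dimensional exponents in the endpoint gradient bound for centered convex maximal operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study how the best constant in
$\|\nabla M_Kf\|_1\le\mathsf C_K\|\nabla f\|_1$ grows with the dimension,
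where $M_K$ is the centered maximal operator of an isotropic convex
body $K\subset\R^d$. Among unconditional bodies the largest constant is
$d^{3/4}$, up to one logarithm. This exponent is attained by the
product of a ball and a cube. The cube itself has constant $\sqrt d$, up
to two logarithms, and no isotropic body has a smaller exponent. The proof reduces the
nonlinear inequality, for an arbitrary convex body and at the cost of
a factor $\log d$, to a linear estimate on one octave of radii. The
linear estimate is obtained from an anisotropic Neumann problem on $K$.
No boundary regularity is assumed. For bodies without symmetries we
obtain $O(d\log d)$, and their optimal exponent is left open.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

We determine the power of the dimension in the endpoint gradient bound
for centered maximal averages over cubes and over the class of
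unconditional convex bodies. The two exponents are $1/2$ and $3/4$.

For $p>1$, Kinnunen's inequality $|\nabla M_Kf|\le M_K|\nabla f|$
\cite{Kin} gives $L^p$ gradient bounds. They are dimension-free for
cubes by Bourgain \cite{Bou}, and for unconditional bodies by Mirek,
Niksi\'nski, Szarek and Wr\'obel \cite{MNSW}. The case $p=1$ is the
question of Haj{\l}asz and Onninen \cite{HO}. For centered operators it
was answered by Kurka \cite{Kur} on the line, by OpenAI \cite{OAI} for
planar disks, and by Long \cite{Long} for each $C^{1,\theta}$ convex
body in each dimension. Long's constants depend on the boundary
regularity, and cubes are left open there. Carneiro and Weigt
\cite[Corollary~1.5]{CW} showed that the endpoint constant of the ball
is at least $c\sqrt d\log d$. They proved a matching upper bound for
radial decreasing functions and for radial indicators.

Let $d\ge2$, let $K\subset\R^d$ be a bounded open convex set containing
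zero, and let $X$ be uniformly distributed in $K$. Put
\[
 A_rf(x)=\E f(x+rX),\qquad M_Kf=\sup_{r>0}A_r|f|,
\]
and let $\mathsf C_K$ be the least constant such that
\begin{equation}\label{eq:endpoint}
 M_Kf\in W^{1,1}_{\rm loc},\qquad
 \|\nabla M_Kf\|_1\le\mathsf C_K\|\nabla f\|_1
 \qquad(f\in W^{1,1}(\R^d)).
\end{equation}
We call $K$ \emph{isotropic} if $X$ has mean zero and identity
covariance. In that case \cite[Theorem~4.1]{KLS} gives
\begin{equation}\label{eq:sandwich}
 B(0,1)\subset K\subset B(0,2d).
\end{equation}
By a linear change of variables, our results hold for any body with
barycenter zero if gradients are measured in the norm
$(\E(X\cdot\xi)^2)^{1/2}$. The body is \emph{unconditional} if it is
invariant under all changes of sign of the coordinates. The letters
$c,C$ denote positive absolute constants.

\begin{theorem}\label{thm:main}
Let $K\subset\R^d$ be an isotropic convex body, $d\ge2$.
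\begin{enumerate}
\item If $K$ is unconditional, then $\mathsf C_K\le Cd^{3/4}\log d$.
If the orthogonal symmetries of $K$ act irreducibly, then
$\mathsf C_K\le Cd^{3/4}(\log d)^{3/2}$.
\item If $K$ is the product of a Euclidean ball of dimension
$\lfloor d/2\rfloor$ and a cube, then $\mathsf C_K\ge cd^{3/4}$.
\item If $K$ is a cube, then $\mathsf C_K\le C\sqrt d\,(\log d)^2$.
\item In all cases $c\sqrt d\le\mathsf C_K\le C\varrho_K^{-1}d\log d$,
where $\varrho_K\ge1$ is the largest radius with $B(0,\varrho_K)\subset K$.
\end{enumerate}
\end{theorem}
\begin{proof}
Theorem~\ref{thm:master} reduces the upper bounds to one octave, where
Propositions~\ref{prop:general}--\ref{prop:cube} prove them. The lower
bounds are Propositions~\ref{prop:lowerall} and~\ref{prop:lowerproduct}.
\end{proof}

\begin{corollary}
The cube has $\mathsf C_K=d^{1/2+o(1)}$, and the supremum of
$\mathsf C_K$ over isotropic unconditional bodies is $d^{3/4+o(1)}$.
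\end{corollary}

For the ball $\varrho_K=\sqrt{d+2}$, so (4) matches the lower bound of
\cite{CW}. Thus the ball and the cube both have the least possible
exponent, while their product has a larger one. In the product, the ball
factor separates about $d$ maximizing radii in one octave, and the cube factor
keeps the gradient large at each of them.

Section~\ref{sec:master} states the reduction to one octave. To apply a
linear estimate to the misaligned part of $\nabla f$, that part must
itself be a gradient. Section~\ref{sec:coarse} arranges this with no
loss in the dimension. Section~\ref{sec:fine} removes the very fine scales.
It uses the scalar pairing of \cite{OAI}, in the form of
\cite[Lemma~A.2]{Long}, and adapts the balanced kernels, anchors and active
levels of \cite[Sections~4--5]{Long}. The new sweep in
Lemma~\ref{lem:anchor} takes the place of boundary regularity.
Section~\ref{sec:assembly} sums the octaves along random lines.
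The exponents are computed in Sections~\ref{sec:octave}
and~\ref{sec:lower}.

\section{A one-octave endpoint theorem}\label{sec:master}

Let $\Gamma_K\ge1$ be the least constant such that
\begin{equation}\label{eq:octave}
 \int_U\sup_{1\le r\le2}|\nabla A_rb|\le\Gamma_K\int_{U+2K}|\nabla b|
\end{equation}
for all bounded open $U$ and all smooth $b$. Dilating $K$ does not change
$\Gamma_K$.

\begin{theorem}\label{thm:master}
If $K$ is convex and satisfies \eqref{eq:sandwich}, then
$\mathsf C_K\le C\Gamma_K\log d$. Moreover
$|D(M_Kf)|(\R^d)\le C\Gamma_K(\log d)|Df|(\R^d)$ for $f\in BV\cap L^1$.
\end{theorem}

The proof ends in Section~\ref{sec:assembly}. Until then fix
$0\le f\in C_c^\infty$. We write $u\lesssim w$, or $u=O(w)$, for
$|u|\le d^Cw$. Let $L\in[d^{C_0},2d^{C_0}]$ be a power of two. The
constants in Sections~\ref{sec:master}--\ref{sec:fine} do not depend on
$C_0$. We choose the absolute constant $C_0$ so large that each of the
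finitely many negative powers of $L$ used below absorbs the factors $d^C$. Put
$a=1/30$ and $\alpha=a/5$. Let $f_t(x)$ be the mean of $f$ over
$x+[-t/2,t/2]^d$.

Let $Q$ be an axis-parallel cube of side $L^4$. Choose a unit vector $e$
with $e\cdot\int_Q\nabla f=|\int_Q\nabla f|$. For dyadic $t\le1$ define
\begin{equation}\label{eq:price}
 \ex(\xi)=|\xi|-e\cdot\xi,\qquad
 \Ex(t)=\sum_q\ex\Big(\int_q\nabla f\Big),\qquad
 \Pi=\Pi_Q=\sum_{t\le L^{-4}}(L^4t)^\alpha\Ex(t),
\end{equation}
where $q$ runs over the dyadic subcubes of $Q$ of side $t$. Let $Q^-$ be
the set of points at distance more than one from $\R^d\setminus Q$.

\begin{lemma}\label{lem:price}
For dyadic $t\le1$,
\[
 \Ex(t)\le\Pi\max\{1,(L^4t)^{-\alpha}\},\qquad
 \int_{Q^-}\ex(\nabla f_t)\le C\Pi\max\{1,(L^3t)^{-\alpha}\}.
\]
\end{lemma}
\begin{proof}
Since $\ex$ is subadditive, $\Ex$ is nonincreasing. This gives the first
bound. Choose a dyadic $t'\in(t/2d,t/d]$. Decompose $x+[-t/2,t/2]^d$ into
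maximal dyadic subcubes of $Q$ of side at most $t'$. A given cube of side
$t'$ is used for a set of $x$ of measure at most $t^d$. For a cube of side
$s=2^{-n}t'$, $n\ge1$, this measure is at most
$(t-s)^d-(t-2s)^d\le2^{-n}t^d$. Subadditivity therefore bounds the
integral by $\sum_{n\ge0}2^{-n}\Ex(2^{-n}t')$.
\end{proof}

For $0<\eps\le1$ put
\[
 \mathcal C_\eps=\{\xi:|\xi-(e\cdot\xi)e|\le\eps\,e\cdot\xi\},\qquad
 N_\eps(\xi)=\dist(\xi,\mathcal C_\eps).
\]
The function $N_\eps$ is subadditive and positively homogeneous. A
\emph{cell} is an open cube $Z\subset Q^-$ of side $L^3$ with an edge
parallel to $e$. Let $Z'$ and $Z''$ consist of its points at distance
more than $L^2$ and $3L^2$, respectively, from $\partial Z$. For a family of disjoint cells
write $Q'=\bigcup Z'$ and $Q''=\bigcup Z''$.

\begin{proposition}\label{prop:local}
The function $S=\max_{1\le r\le2}A_rf$ satisfies
\[
 \int_{Q'}N_\eps(\nabla S)\le C\eps^{-4}\Gamma_K\Pi .
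\]
\end{proposition}
\begin{proof}
At a point of differentiability, $\nabla S=\nabla A_rf$ for every
maximizing $r$. Apply Proposition~\ref{prop:fine}, then
Proposition~\ref{prop:coarse} with $g=f_{L^{-2}}$, and then
Lemma~\ref{lem:price}.
\end{proof}

\section{Monotone approximation without dimensional loss}\label{sec:coarse}

The usual Lipschitz truncation \cite{AF} has constants that depend on the
dimension. We use optimal transport to avoid this loss.

\begin{lemma}\label{lem:trunc}
Let $D\subset\R^n$ be bounded, open and convex. Let $\psi\in BV(D)$ be
bounded, with $|D\psi|\le\frac\eps2dx+\vartheta$ for a positive measure
$\vartheta$. Then some $\eps$-Lipschitz function $\phi$ satisfies
$|\{\phi\ne\psi\}|\le4\vartheta(D)/\eps$.
\end{lemma}
\begin{proof}
We may take $\eps=1$. First let $\psi$ be smooth on $\overline D$. Given
$\eta>0$, choose $q>1$ so that $k(z)=|z|^q+\eta$ lies between $|z|$ and
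$|z|+2\eta$ on $\overline D-\overline D$. Let $\pi$ maximize
\[
 \int\big(\psi(y)-\psi(x)-k(y-x)\big)\,d\pi(x,y)
\]
among positive measures on $\overline D{}^2$ whose two marginals have
density at most one. A maximizer exists by compactness. Let $m$ be its
mass. It is carried by $\{\psi(y)-\psi(x)\ge k(y-x)\}$, and it is an
optimal plan between its marginals for the cost $|y-x|^q$. The
functionals $\int\rho^s$, $s>1$, are displacement convex for this cost
\cite[Proposition~9.3.9]{AGS}. Letting $s\to\infty$, we see that the
image of $\pi$ under $(x,y)\mapsto(1-t)x+ty$ has a density $\rho_t\le1$.
Hence
\[
 m\le\int\frac{\psi(y)-\psi(x)}{|y-x|}\,d\pi
 \le\int_0^1\!\!\int|\nabla\psi|\rho_t\,dx\,dt\le\frac m2+\vartheta(D).
\]
Let $G$ be the set of density points of the set where both marginal
densities are less than one. Then $|D\setminus G|\le2m\le4\vartheta(D)$.
For $x,y\in G$ we have $\psi(y)-\psi(x)\le k(y-x)$, since otherwise
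adding mass near $(x,y)$ would improve $\pi$. If $G$ is nonempty, the
$1$-Lipschitz function $\inf_{y\in G}(\psi(y)+|\cdot-y|)$ is therefore within
$2\eta$ of $\psi$ on $G$. If $G$ is empty, use a constant.

In general, apply this to mollifications of $\psi$ on inner parallel
sets of $D$, with $\eta\to0$. Truncate the resulting functions at
$\pm\|\psi\|_\infty$ and pass to a uniformly convergent subsequence. Fatou's
lemma gives the assertion.
\end{proof}

\begin{proposition}\label{prop:coarse}
For every cell $Z$ and every smooth $g$,
\[
 \int_{Z'}\sup_{1/2\le r\le4}N_\eps(\nabla A_rg)
 \le C\eps^{-2}\Gamma_K\int_Z\ex(\nabla g).
\]
\end{proposition}
\begin{proof}
We may restrict the supremum to rational radii. By coarea and
sublinearity of $N_\eps$, it suffices to treat the indicator of
$E=\{g>\lambda\}\cap Z$, where $\lambda$ is a regular value. Let $\nu$ be
the inner normal on $\Sigma=\{g=\lambda\}\cap Z$. The integral on the
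right is then replaced by
$\gamma=\int_\Sigma(1-\nu\cdot e)\,d\mathcal H^{d-1}$.

Write $Z=D\times(0,L^3)$ with $e$ vertical. Almost every vertical segment of $Z$
meets $\Sigma$ transversally in finitely many points. Let $n_+$ and $n_-$ count
those with $\nu\cdot e>0$ and $\nu\cdot e<0$, so that $|n_+-n_-|\le1$.
Projection to $D$ sends $(\nu\cdot e)_\pm\mathcal H^{d-1}$ on $\Sigma$ to
$n_\pm\,dx'$. In particular $|\{n_->0\}|\le\gamma$.

Let $\psi(x')$ be the length of the part of the segment over $x'$ lying outside $E$.
Then $-D\psi$ is the projection of $\nu'\mathcal H^{d-1}$, where $\nu'$
is the horizontal part of $\nu$. We have
\[
 |\nu'|\le\sqrt{2(1-\nu\cdot e)}
 \le\tfrac\eps2\,\nu\cdot e+\tfrac2\eps(1-\nu\cdot e).
\]
Lemma~\ref{lem:trunc} therefore gives an $\eps$-Lipschitz $\phi$ with
$|\{\phi\ne\psi\}|\le8\gamma/\eps^2$. Let $D_0$ be the union of this
set, $\{n_->0\}$ and the null set of exceptional segments. Let $E_1$ be
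the part of $Z$ above the graph of $\phi$, and put $b=\1_E-\1_{E_1}$.

Over $D\setminus D_0$ the boundaries of $E$ and $E_1$ in $Z$ coincide. Both inner
normals point upward there, so they agree $\mathcal H^{d-1}$-almost
everywhere. Over $D_0$ the two boundaries have area at most $\gamma+|D_0|$ and
$2|D_0|$. Thus $|Db|(Z)\le C\gamma/\eps^2$. Since $D\1_{E_1}$ takes values
in $\mathcal C_\eps$ on $Z$, we have
$N_\eps(\nabla A_r\1_E)\le|\nabla A_rb|$ on $Z'$. Finally apply
\eqref{eq:octave} on three octaves. It extends to $b$ by mollification
and Fatou's lemma, because $Z'+4K\Subset Z$.
\end{proof}

\section{Cancellation of fine errors at a maximizing radius}\label{sec:fine}

Fix $Q$ and $\eps$. Write $N=N_\eps$ and $\delta_j=L^{-2^j}$ for $j\ge0$.

\begin{proposition}\label{prop:fine}
There is $H\ge0$ with $\int H\le\eps^{-4}\Pi$ such that, whenever
$x\in Q'$ and $r$ maximizes $A_rf(x)$ on $[1,2]$,
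\[
 N(\nabla A_rf(x))\le C\Theta(x)+H(x),\qquad
 \Theta=\sup_{1/2\le t\le4}N(\nabla A_tf_{L^{-2}}).
\]
\end{proposition}

\subsection{Pairing and majorants}

\begin{lemma}\label{lem:pair}
On $Q$ we can write $\nabla f=\mathbf m+\sum_{l=0}^J\beta_l$, with bounded
fields and finite $J$, so that $\mathbf m$ takes values in
$\mathcal C_{\eps/2}$ and
$\|\beta_l\|_1\lesssim\eps^{-3}\delta_l^{-4\alpha}\Pi$. For $l\ge1$, the
field $\beta_l$ has integral zero on every dyadic subcube of side
$\delta_l^2$.
\end{lemma}
\begin{proof}
Use orthonormal coordinates for vectors in which $\xi_d=e\cdot\xi$. With
$\tau=\eps/4d$ put $\ell_i(\xi)=\xi_i+\tau\xi_d$ for $i<d$, and
$\ell_d(\xi)=\tau\xi_d-\sum_{i<d}\xi_i$. Their sum is $d\tau\xi_d$. It
follows that $|\xi|\lesssim\eps^{-1}\sum_i|\ell_i(\xi)|$, and that
$\xi\in\mathcal C_{\eps/2}$ if all $\ell_i(\xi)\ge0$. If some
$\ell_i(\xi)<0$, the angle between $\xi$ and $e$ is at least
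$c\tau/\sqrt d$. Hence $\ell_i(\xi)_-\lesssim\eps^{-2}\ex(\xi)$.

Fix $i$ and let $g_J=\ell_i(\nabla f)$. For $l<J$, obtain $g_l$ from
$g_{l+1}$ as follows. On each dyadic subcube of side $\delta_l^4$, delete
whichever of the positive and negative parts has smaller mass, and scale the other
down so as to preserve the integral. Then
$\|(g_l)_-\|_1\lesssim\eps^{-2}\Ex(\delta_l^4)\le\eps^{-2}\delta_l^{-4\alpha}\Pi$.
The last bound also holds for $l=J$ when $J$ is large, since
$\int_Q\ex(\nabla f)=\lim_{t\to0}\Ex(t)$ is finite, and is zero if $\Pi=0$.
The difference $g_l-g_{l-1}$ has norm at most $2\|(g_l)_-\|_1$, and it has
integral zero on the subcubes of side $\delta_{l-1}^4=\delta_l^2$. Now use
$g_J=(g_0)_+-(g_0)_-+\sum_{l\ge1}(g_l-g_{l-1})$ in each coordinate
$\ell_i$.
\end{proof}

Extend these fields by zero. If all $\beta_l$ vanish,
Proposition~\ref{prop:fine} is trivial, so assume that they do not. Let $p$ be
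the gauge of $K$. Let $v=\nabla p$, defined everywhere by a
$0$-homogeneous Borel choice of subgradient, so that $|v|\le1$. Put
$\omega(z)=z/p(z)$. Let $\sigma$ be the cone probability measure on
$\partial K$. In the polar coordinates $z=t\theta$ we have
$dz=d|K|t^{d-1}dt\,d\sigma(\theta)$. Put
\[
 \kappa=|K|^{-1}\max\{1,p\}^{-d-1}.
\]
Then $\int\kappa=d+1$, and $\log\kappa$ is $(d+1)$-Lipschitz. Convexity
gives $|Dv|\le\Delta p$ as measures, and
$\int\kappa\,\Delta p\le\|\nabla\kappa\|_1$. Therefore
\begin{equation}\label{eq:BVv}
 \int|v(z+y)-v(z)|\kappa(z)\,dz\lesssim|y|\qquad(|y|\le1/d).
\end{equation}
Let $y_l$ be the center of the dyadic subcube of side $\delta_l^2$ containing
$y$. Define
\begin{align*}
 B(x)&=\sum_{l\ge0}\delta_l^a\int\kappa(y-x)|\beta_l(y)|\,dy,\\
 F(x)&=\sum_{l\ge1}\delta_l^{-1}\int\kappa(y-x)|v(y-x)-v(y_l-x)|\,|\beta_l(y)|\,dy.
\end{align*}
Then $B>0$, and $\log B$ is $(d+1)$-Lipschitz. By \eqref{eq:BVv} and
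Lemma~\ref{lem:pair},
\begin{equation}\label{eq:BF}
 \|F\|_1\lesssim\|B\|_1\lesssim\eps^{-3}L^{-\alpha}\Pi.
\end{equation}

\subsection{Anchors on an arbitrary convex boundary}
Given $x$ and $r$, write $[g]=|K|^{-1}r^{-d}\int g(y')\,dy'$. Inside
these brackets, $p$, $v$ and $\omega$ are evaluated at $y'-x$.

\begin{lemma}\label{lem:anchor}
Let $0\le\mu\in L^1$ and $0<\delta\le1/L$. Let $T>0$ be a function with
$(d+1)$-Lipschitz logarithm. The pairs $(x,y)$ with
$1-\delta\le p(y-x)\le2+\delta$ can be divided measurably into good and
bad pairs so that
\[
 \int_{\{x:(x,y)\ \rm bad\}}\kappa(y-x)\,dx\lesssim\delta^{1/6}
 \qquad\text{for every }y,
\]
and so that the following holds. If $(x,y)$ is good and
$|p(y-x)-r|\le\delta$, then $1+\delta\le r\le2-\delta$. Moreover, if
$\chi=\1_{\{p<t\}}$ or $\chi=\min\{1,(t-p)_+/\delta\}$ with
$|t-r|\le\delta$, then
\begin{equation}\label{eq:conc}
 [\chi\mu]\le T(x)\quad\Longrightarrow\quad
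 \big[\1_{\{p\ge r-\delta\}}\chi\,|v-v(y-x)|\,\mu\big]\lesssim\delta^{1/6}T(x).
\end{equation}
\end{lemma}
\begin{proof}
Fix $y$ and $\theta\in\partial K$. For $1\le s\le2$ put $x_s=y-s\theta$,
$\widetilde T(s)=2|K|s^dT(x_s)$ and $\phi_s(y')=s-p(y'-x_s)$. For each $s$
and almost every $y'$,
\[
 \partial_s\phi_s(y')=1-v(y'-x_s)\cdot\theta\ge0.
\]
Let $\psi$ be either $\1_{(0,\infty)}$ or $\min\{1,(\cdot)_+/\delta\}$.
For $|o|\le2\delta$ define
\[
 \Psi(s,o)=2\delta-o+\frac1{\widetilde T(s)}
 \int\!\!\int_{-2\delta}^o\psi(\phi_s+o')\,do'\,\mu\,dy'.
\]
The minimum $\Psi(s)=\min_o\Psi(s,o)$ is Lipschitz and lies in
$[0,4\delta]$. It is attained at the largest $o=o_s$ for which
$\int\psi(\phi_s+o)\mu\le\widetilde T(s)$, or at $o_s=-2\delta$ if there
is no such $o$. For almost every $s$, touching gives
$\Psi'(s)=\partial_s\Psi(s,o_s)\ge D(s)-4\delta|\widetilde T'/\widetilde T|$,
where
\[
 D(s)=\frac1{\widetilde T(s)}\int
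 \big(\psi(\phi_s+o_s)-\psi(\phi_s-2\delta)\big)\,\partial_s\phi_s\,\mu\,dy'\ge0.
\]
Consequently $\int_1^2D(s)\,ds\lesssim\delta$.

Put $\eta=\delta^{1/3}$ and
$\Delta_i(z)=p(z+\eta e_i)+p(z-\eta e_i)-2p(z)\ge0$. By \eqref{eq:BVv},
$\int\Delta_i\kappa\lesssim\eta^2$. Call $(x_s,y)$ good if
$1+2\delta\le s\le2-2\delta$, if $D(s)\le\delta^{1/2}$ for both choices of
$\psi$, and if $\sum_i\Delta_i(s\theta)\le\delta^{1/2}$. All other pairs are bad. Markov's
inequality and polar coordinates give the bound for bad pairs.

Let $(x_s,y)$ be good and put $\bar v=v(\theta)$. Every value of $v$
satisfies $v\cdot z\le p(z)$ for all $z$, and $\bar v\cdot\theta=1$.
Testing at $z=s\theta\pm\eta e_i$ gives
$\eta|v_i-\bar v_i|\le\Delta_i(s\theta)+s(1-v\cdot\theta)$. Hence
\[
 |v-\bar v|\lesssim\delta^{1/6}+\delta^{-1/3}\partial_s\phi_s.
\]
We have $\chi=\psi(\phi_s+t-s)$, and $[\chi\mu]\le T(x_s)$ implies
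$t-s\le o_s$. Also $\psi(\phi_s-2\delta)=0$ where $p\ge r-\delta$. Thus
$[\1_{\{p\ge r-\delta\}}\chi\,\partial_s\phi_s\,\mu]\le4\delta^{1/2}T(x_s)$,
which proves \eqref{eq:conc}.
\end{proof}

At each level $j\ge0$ apply the lemma with $\delta_j$, $\mu_j$ and $T_j$, where
\[
 \nu_j=\sum_{l\le j}|\beta_l|,\qquad\mu_j=|\mathbf m|+\nu_j,\qquad
 T_j=\eps^{-1}\delta_j^{-2a}B.
\]
The right side of \eqref{eq:conc} becomes
$\delta_j^{5a}T_j=\eps^{-1}\delta_j^{3a}B$. Let $W_j(x)$ be the integral of
$\kappa(y-x)\nu_j(y)$ over those $y$ for which $(x,y)$ is bad at level $j$. Put
\[
 E_j=\{F>\delta_j^{-1/2}B\}\cup\{W_j>\delta_j^aB\}.
\]
On $E_j$ we have $\delta_j^{-a}B\le\delta_j^{1/2-a}F+\delta_j^{-2a}W_j$. Also
$\|W_j\|_1\lesssim\delta_j^{5a}\|\nu_j\|_1\le\delta_j^{4a}\|B\|_1$. Therefore
\begin{equation}\label{eq:exceptional}
 \sum_j\int_{E_j}\delta_j^{-a}B\lesssim\|B\|_1.
\end{equation}

\subsection{Comparison of balanced windows}
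\begin{proof}[Proof of Proposition~\ref{prop:fine}]
Fix $x$ and $r$, and write $u_t=A_tf(x)$. Define
\[
 P(t)=t\nabla A_tf(x)=d\int v(\theta)f(x+t\theta)\,d\sigma,\qquad
 R(t)=d\int\big(f(x+t\theta)-u_r\big)\,d\sigma.
\]
Polar coordinates give
\begin{equation}\label{eq:R}
 t^{d-1}R(t)=\partial_t\big(t^d(u_t-u_r)\big).
\end{equation}
A \emph{window of level $j$} is an interval $I=[t-\delta_j,t]$ with
$r\le t\le r+\delta_j$. Give it the probability measure proportional to
$\tau^{d-1}d\tau$, and let $P_I,R_I$ be the means of $P,R$. Put
$\chi_I=\min\{1,(t-p)_+/\delta_j\}$. Let $\chi_I^*\le2\chi_I$ be the
probability that $\tau>p$. The window of level $\infty$ is $I_\infty=\{r\}$,
with $\chi=\chi^*=\1_{\{p<r\}}$. In all cases
$P_I=c_I[\chi_I\nabla f]$ with $1/2\le c_I\le4$. Integrating the
derivative of $P-\bar vR$ gives, for any vector $\bar v$,
\begin{equation}\label{eq:row}
 (P_I-\bar vR_I)-(P_{I'}-\bar vR_{I'})
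 =\big[(\chi_I^*-\chi_{I'}^*)\,r^dp^{1-d}(v-\bar v)\,\omega\cdot\nabla f\big].
\end{equation}

\emph{Step 1: the fine tails.}
On $\{p\le r+2\delta_0\}$ we have $|K|^{-1}r^{-d}\le C\kappa$. Let $i\ge1$,
and let $g\lesssim1$ be supported in $\{p\le r+\delta_0\}$, with Lipschitz
constant $O(\delta_i^{-1})$. Subtracting values at the centers of the subcubes of
side $\delta_i^2$ gives, componentwise,
\begin{equation}\label{eq:cancel}
 [g\beta_i]\lesssim\delta_i^{1-a}B,\qquad
 [vg\beta_i]\lesssim\delta_i^{1-a}B+\delta_iF.
\end{equation}
Call $j$ \emph{active} if the integral of $\kappa(y-x)\nu_j(y)$ over the
shell $|p(y-x)-r|\le\delta_j$ exceeds $\delta_j^aB$. The $\nu_j$ are
uniformly bounded, so only finitely many levels are active.

Suppose that $j\le l\le\infty$ and that no level strictly between $j$ and $l$ is
active. Let $I$ have level $l$ and $I'$ level $j$, and put
$\beta_{>j}=\sum_{i>j}\beta_i$. We claim that
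\begin{equation}\label{eq:tail}
 [\chi_I\beta_{>j}]\lesssim\delta_j^aB,
\end{equation}
and that $\beta_{>j}$ contributes $O(\delta_j^aB+\delta_jF)$ to
\eqref{eq:row} when $|\bar v|\le1$. For $i\ge l$ use \eqref{eq:cancel}. For
$j<i<l$, first replace $I$ by a window of level $i$. This changes the
kernels only in an inactive shell and costs $O(\delta_i^aB)$. Then use
\eqref{eq:cancel}, and sum over $i$.

Since $[\chi_I\nu_j]\le C\delta_j^{-a}B$, the vector $[\chi_I\nabla f]$ is
within $O(\delta_j^{-a}B)$ of $[\chi_I\mathbf m]\in\mathcal C_{\eps/2}$.
Also $e\cdot\mathbf m\ge|\mathbf m|/2$. Thus
\begin{equation}\label{eq:restart}
 N(P_I)\lesssim\delta_j^{-a}B,\qquad\text{and}\qquad
 N(P_I)>0\ \Longrightarrow\ [\chi_I\mu_j]\lesssim\delta_j^aT_j.
\end{equation}

\emph{Step 2: the first active level.}
Let $l$ be the first active level, or $\infty$ if there is none. We claim that every
window $I$ of level $l$ satisfies
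\begin{equation}\label{eq:first}
 N(P_I)\le C\Theta+O(B).
\end{equation}
First let $I$ be any window of level zero. Shift it down by $d\delta_0^2$, and average
its kernel over translations by a centered cube of side $\delta_0^2$. The result
$\widetilde\chi$ satisfies $0\le\chi_I-\widetilde\chi\le2d\delta_0$ and
$N([\widetilde\chi\nabla f])\le C\Theta$. In
$[(\chi_I-\widetilde\chi)\nabla f]$, the field $\mathbf m$ contributes a
vector of the cone, and the $\beta_i$ contribute $O(B)$. So \eqref{eq:first} holds at level
zero. If $I$ has level $l\ge1$, compare it with $I'=[r-\delta_0,r]$. The difference
$\chi_I-\chi_{I'}$ is nonnegative and is supported in the shell
of level zero, which is inactive. Together with \eqref{eq:tail}, this proves
\eqref{eq:first}.

\emph{Step 3: consecutive active levels.}
Call an active level $j$ \emph{regular} if $x\notin E_j$. Its shell then
contains a point $y$ such that $(x,y)$ is good. Put $v_j=v(y-x)$. All windows
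of level $j$ lie in $[1,2]$. By \eqref{eq:R} and maximality, $R_I\ge0$ for
$I=[r-\delta_j,r]$ and $R_I\le0$ for $I=[r,r+\delta_j]$. Let $I_j$ be the
leftmost window of level $j$ with $R_{I_j}=0$. Since $r$ is an interior
maximum, we also have $R_{I_\infty}=0$.

Let $j$ be regular. Let $l$ be the next active level, assumed regular, or
$\infty$ if there is none. We prove
\begin{equation}\label{eq:increment}
 N(P_{I_l})\le N(P_{I_j})+O(\eps^{-1}\delta_j^aB).
\end{equation}
We may assume $N(P_{I_l})>0$. Then
$[\chi_{I_l}\mu_j]\lesssim\delta_j^aT_j$ by \eqref{eq:restart}.

We first show that $[\chi_{I_j}\mu_j]\le T_j$. The window
$I^-=[r-\delta_j,r]$ has $\chi_{I^-}\le\chi_{I_l}$. Hence
$[\chi_{I^-}\mu_j]$ and $P_{I^-}$ are $O(\delta_j^aT_j)$. If the assertion
fails, some window $I^+$ between $I^-$ and $I_j$ has
$[\chi_{I^+}\mu_j]=T_j$. Let $I=[t-\delta_j,t]$ be either of $I^\pm$. The choice of
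$I_j$, \eqref{eq:R} and $u_t\le u_r$ give
\[
 0\le R_I\le C\delta_j^{-1}(u_r-u_{t-\delta_j})=C[g\cdot\nabla f],
\]
where
\[
 g=\frac{r^d}{\delta_j}\,p\,\omega\int_{t-\delta_j}^r\tau^{-d-1}\1_{\{p<\tau\}}\,d\tau.
\]
Here $g\lesssim\chi_{I^-}$, and $g$ has Lipschitz constant
$O(\delta_j^{-1})$. By \eqref{eq:cancel}, $R_{I^\pm}\lesssim\delta_j^aT_j$.
Apply \eqref{eq:row} to $I^+$ and $I^-$ with $\bar v=v_j$. By \eqref{eq:conc}
and Step~1 its right side is $O(\delta_j^aT_j)$, so
$P_{I^+}\lesssim\delta_j^aT_j$. On the other hand,
$e\cdot[\chi_{I^+}\nabla f]\ge T_j/2-O(\delta_j^aT_j)$. This contradicts
the choice of $L$.

Next we show that
\begin{equation}\label{eq:secondkernel}
 \big[\1_{\{p\ge r-\delta_j\}}\chi_{I_l}|v-v_j|\,\mu_j\big]\lesssim\delta_j^{5a}T_j.
\end{equation}
Let $t$ be the right endpoint of $I_l$. If $[\1_{\{p<t\}}\mu_j]\le T_j$,
this follows from \eqref{eq:conc}. That is always the case when $l=\infty$.
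Otherwise choose $t^*<t$ with $[\1_{\{p<t^*\}}\mu_j]=T_j$. Then
\eqref{eq:conc} handles the region $p<t^*$. Since $\chi_{I_l}=1$ on
$\{p\le r-\delta_l\}$, we have
\[
 [\1_{\{r-\delta_l\le p<t^*\}}\mu_j]\ge T_j/2.
\]
Both $\chi=\1_{\{p<t^*\}}$ and $\chi=\chi_{I_l}$ satisfy
$[\chi\mu_l]\le T_j+C\delta_l^{-a}B\le T_l$. Apply \eqref{eq:conc} at
levels $j$ and $l$ on the layer just displayed. Since
$\delta_l^{5a}T_l\le\delta_j^{5a}T_j$, this gives
$|v_j-v_l|\lesssim\delta_j^{5a}$. The region $p\ge t^*$ is now handled by
\eqref{eq:conc} for $\chi_{I_l}$ at level $l$. This proves
\eqref{eq:secondkernel}.

Finally apply \eqref{eq:row} to $I_l$ and $I_j$ with $\bar v=v_j$. Both
means of $R$ vanish. The fields $\mathbf m,\beta_0,\dots,\beta_j$
contribute $O(\delta_j^{5a}T_j)$, by \eqref{eq:conc} for $\chi_{I_j}$ and by
\eqref{eq:secondkernel}. The tail contributes $O(\delta_j^aB)$, by Step~1 and
$F\le\delta_j^{-1/2}B$. This proves \eqref{eq:increment}.

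\emph{Step 4: summation.}
If every active level is regular, start from \eqref{eq:first}. Otherwise
let $j$ be the last active level that is not regular, and start at the
next active level, or at $\infty$, with the first bound in
\eqref{eq:restart}. Adding the increments \eqref{eq:increment} gives
\[
 N(\nabla A_rf(x))\le N(P(r))\le C\Theta+
 d^C\Big(\eps^{-1}B+\sum_j\delta_j^{-a}B\1_{E_j}\Big).
\]
Let $H$ be the last term. It does not depend on $r$. By \eqref{eq:BF} and
\eqref{eq:exceptional}, $\int H\le d^CL^{-\alpha}\eps^{-4}\Pi\le\eps^{-4}\Pi$.
\end{proof}

\section{Global assembly along Gaussian lines}\label{sec:assembly}

As in the one-dimensional theory \cite{Kur,BW}, only those oscillations of
the maximal function that stay above $f$ need an estimate.

\begin{proof}[Proof of Theorem~\ref{thm:master}]
Let $0\le f\in C_c^\infty$ and $M=M_Kf$. The function $M$ is Lipschitz. At
a point of differentiability with a maximizing radius $r>0$, we have
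$\nabla M=P(r)/r$ and $R(r)=0$ in the notation above. Hence
$|\nabla M|\le dM/r$. For large $|x|$ this decays like $|x|^{-d-1}$, so
$\nabla M\in L^1$. Let $\Omega_k$ be the set where $M>f$ and the largest
maximizing radius lies in $[2^k,2^{k+1})$.

Let $h$ be a standard Gaussian vector. Consider a point $x$ where $M$ is
differentiable and $\partial_hM>0$. On the oriented line $x+\R h$, it is the
left endpoint of a component of $\{M>M(x)\}$. Put $x$ in $G_h$ if
$f\le M(x)$ throughout this component. If $M(x)=f(x)$, the two gradients agree and
$x\notin G_h$. On each line and for each $\lambda>0$, the components of
$\{M>\lambda\}$ that meet $\{f>\lambda\}$ are no more numerous than the
components of $\{f>\lambda\}$. The area formula on lines therefore gives
\begin{equation}\label{eq:lines}
 \frac{\|\nabla M\|_1}{\sqrt{2\pi}}\le\frac{\|\nabla f\|_1}{\sqrt{2\pi}}
 +\sum_{k\in\mathbb Z}Y_k,\qquad
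 Y_k=\E\int_{G_h\cap\Omega_k}\partial_hM.
\end{equation}
Put $V(t)=\|\nabla f_t\|_1$. We will prove
\begin{equation}\label{eq:Yk}
 Y_k\le\frac15\int_{\Omega_k}|\nabla M|
 +C\Gamma_K\sum_{t\le L^{-4}}(L^4t)^\alpha\big(V(2^kt)-V(2^kL^4)\big),
\end{equation}
where $t$ is dyadic. By scaling we may take $k=0$.

Tile $\R^d$ by a uniformly translated grid of cubes $Q$ of side $L^4$. For
each $Q$, take a uniformly translated grid of side $L^3$ with one axis along
its vector $e$, and keep the cubes contained in $Q^-$ as cells. Each point
lies in some $Q''$ with probability at least $1/2$. The expectation of
$\sum_Q\Ex(t)$ is $V(t)-V(L^4)$. It is thus enough to prove, for each
$Q$, that
\begin{equation}\label{eq:cellbound}
 \E\int_{G_h\cap\Omega_0\cap Q''}\partial_hM
 \le\frac1{10}\int_{\Omega_0\cap Q''}|\nabla M|+C\Gamma_K\Pi.
\end{equation}

Put $\Phi(\xi)=|\xi|\,\big|\xi/|\xi|-e\big|^6$, with $\Phi(0)=0$. Then
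$\Phi\le C\int_0^1\eps^4N_\eps\,d\eps$ and $\Phi\le C\ex$. By
Proposition~\ref{prop:local},
\begin{equation}\label{eq:Phi}
 \int_{Q'}\Phi(\nabla S)\le C\Gamma_K\Pi.
\end{equation}
Let $\mathcal A$ be the event that $h\cdot e\ge1/10$ and $|h|\le L$. For a unit
vector $\xi$, write $h\cdot\xi=h\cdot e+h\cdot(\xi-e)$. The last term is
Gaussian with standard deviation $|\xi-e|$. It follows that, for all $\xi$,
\begin{equation}\label{eq:gauss}
 \E\1_{\mathcal A^c}(h\cdot\xi)_+\le\tfrac1{10}|\xi|+C\Phi(\xi),\qquad
 \E\1_{\mathcal A}\big(h\cdot\xi-\tfrac1{20}|\xi|\big)_-\le C\Phi(\xi).
\end{equation}
Since $\nabla M=\nabla S$ almost everywhere on $\Omega_0$, the first bound
and \eqref{eq:Phi} handle the event $\mathcal A^c$.

Let $h\in\mathcal A$, $x\in G_h\cap\Omega_0\cap Q''$ and $\lambda=M(x)$. On
$x+\R h$, a component of $\{S>\lambda\}$ begins at $x$. It lies in the
component of $\{M>\lambda\}$ that begins there, so $f\le\lambda$ on it.
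Different points $x$ on the same line and level give disjoint components.
If the component ends at $x+th$ with $t\le2L$, its endpoint is an
exit of $S$ from $(\lambda,\infty)$ inside $Q'$. Otherwise
$f(x+th+Lh)\le\lambda<S(x+th)$ for all $0<t<L$. Integrating over lines
and levels gives
\begin{equation}\label{eq:shortlong}
 \int_{G_h\cap\Omega_0\cap Q''}\partial_hM\le\int_{Q'}(\partial_hS)_-
 +\frac1L\int_{Q_h}\big(S(x)-f(x+Lh)\big)_+dx,
\end{equation}
where $Q_h=\{x:[x,x+Lh]\subset Q'\}$. By \eqref{eq:Phi} and
\eqref{eq:gauss}, the first term has expectation at most $C\Gamma_K\Pi$ on
$\mathcal A$.

For the second term, let $U$ be the $10d$-neighborhood of $Q'$. If
$|z|\le b/2$, then $((be+z)\cdot\xi)_-\le3b\,\ex(\xi)$, because the left side
vanishes unless $\ex(\xi)\ge|\xi|/2$. The function $f_{2t}$ is an average of
translates of $f_t$ by vectors of length at most $dt/2$. Integration along
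segments therefore gives
\[
 \int_U\big(f_t(y+dte)-f_{2t}(y+2dte)\big)_+dy
 \le3dt\int_{Q^-}\ex(\nabla f_t).
\]
Sum over dyadic $t\le1/2$, using Lemma~\ref{lem:price}, and argue in the same way in
the direction $-e$. This gives
\begin{equation}\label{eq:chain}
 \int_U\big(f(y)-f_1(y+de)\big)_+dy
 +\int_U\big(f_1(y-de)-f(y)\big)_+dy\lesssim\Pi.
\end{equation}
For $z\in2K$, one more segment, with $b=8d$, gives
$\int_{Q'}(f(x+z)-f_1(x+9de))_+dx\lesssim\Pi$. The kernels of the averages
defining $S$ are at most $2\kappa\1_{2K}$. Hence
\begin{equation}\label{eq:Sf}
 \int_{Q'}\big(S(x)-f_1(x+9de)\big)_+dx\lesssim\Pi.
\end{equation}
Finally, since $10d/L\le1/20$,
\[
 \frac1L\int_{Q_h}\big(f_1(x+9de)-f_1(x+Lh-de)\big)_+dx
 \le\int_{Q^-}\big(h\cdot\nabla f_1-\tfrac1{20}|\nabla f_1|\big)_-.
\]
By \eqref{eq:gauss} and Lemma~\ref{lem:price}, the right side has expectation at
most $C\Pi$ on $\mathcal A$. The factor $1/L$ in \eqref{eq:shortlong} absorbs
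the powers of $d$ in \eqref{eq:chain} and \eqref{eq:Sf}. This proves
\eqref{eq:cellbound}, and hence \eqref{eq:Yk}.

Telescoping gives
$\sum_k(V(2^kt)-V(2^kL^4))\le\log_2(L^4/t)\|\nabla f\|_1$. Sum
\eqref{eq:Yk} over $k$ and absorb $\frac15\|\nabla M\|_1$ in \eqref{eq:lines}. We
obtain $\|\nabla M\|_1\le C\Gamma_K(\log L)\|\nabla f\|_1$, and
$\log L\le C\log d$.

For $f\in BV\cap L^1$, approximate $|f|$ strictly by nonnegative functions
in $C_c^\infty$. The approximants and their maximal functions converge in
$L^q$ for $1<q<d/(d-1)$. Lower semicontinuity gives the variation bound.
By \cite[Theorem~9.1]{Long}, if $0\le g\in BV\cap L^1$ and its maximal function
$u$ for a bounded, compactly supported probability kernel is locally $BV$,
then $|D^su|\le|D^sg|$. Thus $M_Kf\in W^{1,1}_{\rm loc}$ when
$f\in W^{1,1}$.
\end{proof}

\section{Octave constants of convex bodies}\label{sec:octave}

Let $K$ be isotropic, and let $U$ and $b$ be as in \eqref{eq:octave}. We will use
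the elementary bound
\begin{equation}\label{eq:ftc}
 \sup_{1\le r\le2}|g(r)|\le|g(1)|+\int_1^2|\partial_r(rg(r))|\,dr.
\end{equation}

\begin{proposition}\label{prop:general}
$\Gamma_K\le1+(d+1)/\varrho_K$.
\end{proposition}
\begin{proof}
We have
$\partial_r(r\nabla A_rb)=d\int v(\theta)\,\theta\cdot\nabla b(x+r\theta)\,d\sigma$.
Here $|v|\le1/\varrho_K$, and
$d\int|\theta\cdot\xi|\,d\sigma=(d+1)\E|X\cdot\xi|\le(d+1)|\xi|$. Apply
\eqref{eq:ftc} and Fubini's theorem.
\end{proof}

To improve this bound, we split off a boundary layer described by a smooth matrix
field $W$ on $\overline K$. For fixed $z\in2K$ and $\xi$, bound
$r^{-d}|W(z/r)\xi|$ on $\max\{1,p(z)\}\le r\le2$ by its value at $r=2$ plus
its variation. Integration in $z$ gives
\begin{multline}\label{eq:layer}
 \int_U\sup_{1\le r\le2}\big|\E\,W(X)\nabla b(x+rX)\big|\,dx\\
 \le\int_{U+2K}\E\Big(2d\,|W(X)\nabla b(y)|
 +|(X\cdot\nabla W)(X)\nabla b(y)|\Big)\,dy.
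\end{multline}

\subsection{An anisotropic Neumann problem}
Neumann problems and the Bochner formula were applied to unconditional
bodies by Klartag \cite{Kla}. Here the metric is chosen according to the
directions of $\nabla b$.

\begin{proposition}\label{prop:uncond}
If $K$ is unconditional, then $\Gamma_K\le Cd^{3/4}$. If its orthogonal
symmetries act irreducibly, then $\Gamma_K\le Cd^{3/4}\sqrt{\log d}$.
\end{proposition}
\begin{proof}
Approximate $K$ from inside by smooth convex bodies with the same
symmetries. The moments and projections used below converge, and
\eqref{eq:octave} passes to the limit. So we may argue as if $K$ were
smooth. Normalize $\int_{U+2K}|\nabla b|=1$. In the unconditional case put
$s_i=\int_{U+2K}(\partial_ib)^2/|\nabla b|$, and in the irreducible case put
$s_i=1/d$. A quadratic form $q$ that is invariant under the symmetries is diagonal
in the first case and scalar in the second. So if $q\ge0$,
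Cauchy--Schwarz gives
\begin{equation}\label{eq:forms}
 \int_{U+2K}q(\nabla b)^{1/2}\le\Big(\sum_is_iq(e_i)\Big)^{1/2}.
\end{equation}
Put $\lambda_i=(d+d^2s_i)^{-1}$. Then $\sum_i\lambda_i^{-1}=2d^2$ and
$s_i\le d^{-2}\lambda_i^{-1}$. Let $n$ be the outer normal. For each $j$ solve
\[
 \sum_i\lambda_i\partial_i^2\zeta_j=\zeta_j\ \text{ in }K,\qquad
 \sum_i\lambda_in_i\partial_i\zeta_j=n_j\ \text{ on }\partial K.
\]
Put $W_{ji}=\lambda_i\partial_i\zeta_j$. Integration by parts gives
\begin{equation}\label{eq:energy}
 \mathcal J_j:=\E\,\partial_j\zeta_j
 =\E\Big(\zeta_j^2+\sum_i\lambda_i(\partial_i\zeta_j)^2\Big).
\end{equation}
Let $\mathcal J=\sum_j\mathcal J_j$. In the coordinates
$z_i/\sqrt{\lambda_i}$, the function $z_j/\lambda_j-\zeta_j$ has zero normal
derivative. For such a function on a convex domain, Reilly's formula \cite{Rei} bounds the
$L^2$ norm of the Hessian by that of the Laplacian. Thus
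$\sum_{i,k}\lambda_i\lambda_k\E(\partial_i\partial_k\zeta_j)^2\le\E\zeta_j^2$.
Consequently
\[
 \sum_{i,j}s_i\,\E W_{ji}^2\le\frac{\mathcal J}{d^2},\qquad
 \sum_{i,j,k}s_i\lambda_k\,\E(\partial_kW_{ji})^2\le\frac{\mathcal J}{d^2}.
\]
By uniqueness of $\zeta$, the forms $\E|W\xi|^2$ and
$\sum_k\lambda_k\E|\partial_kW\xi|^2$ are invariant. Also
$\E\sum_kX_k^2/\lambda_k=2d^2$. By \eqref{eq:forms} and Cauchy--Schwarz, the
right side of \eqref{eq:layer} is at most $4\sqrt{\mathcal J}$.

The $j$th row of $I-W$ is tangent to $\partial K$ and has divergence
$-\zeta_j$. The remaining part of $\nabla A_rb$ is therefore
\[
 g(r)=\E(I-W(X))\nabla b(x+rX)=r^{-1}\E\,\zeta(X)b(x+rX).
\]
It satisfies $\partial_r(rg)=\E\,\zeta(X)\,X\cdot\nabla b(x+rX)$, and
$\E|\zeta||X\cdot\xi|\le\sqrt{\mathcal J}|\xi|$. Moreover
$\int_U|g(1)|\le1+4\sqrt{\mathcal J}$. By \eqref{eq:ftc}, the left side of
\eqref{eq:octave} is at most $1+9\sqrt{\mathcal J}$. It remains to bound
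$\mathcal J$.

\emph{Unconditional bodies.}
Every smooth function $\phi$ on an interval $[t_0,t_1]$ satisfies
\[
 |\phi(t_1)-\phi(t_0)|^2\le2\lambda^{-1/2}\int_{t_0}^{t_1}(\phi^2+\lambda\phi'^2).
\]
Indeed, the extremal is a hyperbolic sine centered at the midpoint, and the
best constant is $2\lambda^{-1/2}\tanh((t_1-t_0)/2\sqrt\lambda)$. The projection of $K$
onto $e_j^\perp$ equals $K\cap e_j^\perp$. Its measure is at most $|K|$, because an
even log-concave density of variance one is at most one. Apply the
inequality to $\zeta_j$ on the chords parallel to $e_j$. Cauchy--Schwarz and
\eqref{eq:energy} give $\mathcal J_j^2\le2\lambda_j^{-1/2}\mathcal J_j$.
Hence $\mathcal J\le2\sum_j\lambda_j^{-1/2}\le3d^{3/2}$.

\emph{Irreducible bodies.}
Now every $\lambda_i$ equals $\lambda=1/2d$. The map $\Psi(z)=z-\lambda\zeta(z)$
solves $\Psi-\lambda\Delta\Psi=z$ with zero normal derivative. Thus
$\Psi(z)=\E_zX_\tau$, where $X_t$ is reflected Brownian motion with
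generator $\Delta$, and $\tau$ is an independent exponential time of mean
$\lambda$. On a convex domain, synchronous coupling shows that $\Psi$ is $1$-Lipschitz. For the
stationary process, time reversal writes $X_0-X_t$ as the average of two
Gaussian vectors of covariance $2tI$ \cite{LZ}. So
$\E p(\zeta(X))\le\sqrt{2/\lambda}\,\E p(h)$, with $h$ standard Gaussian. The
mean-norm estimate for isotropic bodies \cite{Biz} gives
$\E p(h)\le C\log d$. The divergence theorem, used twice, yields
\[
 \mathcal J=d\int v\cdot\zeta\,d\sigma\le d\int p(\zeta)\,d\sigma
 \le d\,\E p(\zeta)+\frac2\lambda\E|X|\le Cd^{3/2}\log d.\qedhere
\]
\end{proof}

\subsection{The cube}
For the cube, the dilation field can also be moved into a boundary layer.

\begin{proposition}\label{prop:cube}
If $K$ is a cube, then $\Gamma_K\le C\sqrt d\log d$.
\end{proposition}
\begin{proof}
Dilate to $K=[-1,1]^d$. Put $w_0=1$ and $w_m(t)=t^{2^m}$ for $1\le m\le n$,
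where $d\le2^n<2d$. For $W=\operatorname{diag}(w_n(z_j))$, the right side of
\eqref{eq:layer} is at most $C\sqrt d\int_{U+2K}|\nabla b|$. The rest of
$\nabla A_rb$ is $\sum_{m=1}^ng^m(r)$, where
\[
 g^m_j(r)=\E\,q_j(X)\cdot\nabla b(x+rX),\qquad
 q_j(z)=\phi(z_j)e_j,\qquad\phi=w_{m-1}-w_m.
\]
Fix $m$. Put $\psi(t)=t(1-w_m(t))$ and $\pi(z)=(\psi(z_i))_i$. The fields
$q_j$ and $\pi$ are tangent to $\partial K$. Write
$\xi=\nabla b(x+rX)$. Integration by parts gives
$\partial_r(rg_j^m)=-\E(\dv q_j)\,X\cdot\xi$, and also
\[
 \E(\dv q_j)\,\pi\cdot\xi=\E(\dv\pi)\,q_j\cdot\xi
 +\E(\pi\cdot\nabla q_j-q_j\cdot\nabla\pi)\cdot\xi,
\]
because the terms containing the Hessian of $b$ cancel. Thus
$-\partial_r(rg^m_j)$ is the expectation of
\[
 \phi'(X_j)\sum_iX_iw_m(X_i)\xi_i
 +\phi(X_j)\xi_j\sum_i\psi'(X_i)
 +(\psi\phi'-\phi\psi')(X_j)\,\xi_j.
\]
After integration in $x$ and Fubini's theorem, we may regard $\xi$ as a fixed
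unit vector. The variables $X_iw_m(X_i)$ and $\psi'(X_i)$ have mean zero.
Moreover $\E\phi^2+\E w_m^2\le C2^{-m}$ and $\E\phi'^2+\E\psi'^2\le C2^m$. By
Cauchy--Schwarz, the Euclidean norms in $j$ of the first two terms have
expectation at most $C\sqrt{d2^m}\,2^{-m/2}$. For the third term the bound is
$C2^{m/2}$. By \eqref{eq:ftc}, each of the $n$ values of $m$ contributes at
most $C\sqrt d$.
\end{proof}

\section{Lower bounds and the extremal product}\label{sec:lower}

\begin{proposition}\label{prop:lowerall}
Every isotropic convex body has $\mathsf C_K\ge c\sqrt d$.
\end{proposition}
\begin{proof}
Let $f$ be the density of a standard Gaussian vector $h$, so that
$\|\nabla f\|_1\le\sqrt d$. Then $A_rf$ is the density of $h-rX$. The
thin-shell theorem \cite{KL} states that
$\operatorname{Var}|X|^2\le Cd$. So, for $1\le r\le2$, at least half of the mass of
$A_rf$ lies in the set
\[
 \big||x|^2-d(1+r^2)\big|\le C\sqrt d.
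\]
We can choose at least $c\sqrt d$ radii for which these sets are disjoint. Since
$M_Kf$ tends to zero at infinity, integration along rays gives
\[
 \|\nabla M_Kf\|_1\ge(d-1)\int\frac{M_Kf(x)}{|x|}\,dx\ge cd.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:lowerproduct}
Let $n=\lfloor d/2\rfloor$ and
$K=B^n(0,\sqrt{n+2})\times(-\sqrt3,\sqrt3)^{d-n}$. Then
$\mathsf C_K\ge cd^{3/4}$.
\end{proposition}
\begin{proof}
By Proposition~\ref{prop:lowerall} we may assume that $d$ is large. Put
$s=d^{-1/2}$ and let $f$ be the density of $sh$, so that
$\|\nabla f\|_1\le d$. Split $X=(X',X'')$ and $h=(h',h'')$ according to the
product. Then $A_rf(x,y)=\phi_r(x)\psi_r(y)$, where $\phi_r$ and $\psi_r$ are
the densities of $sh'-rX'$ and $sh''-rX''$. Let $1\le r\le2$.

Since $\E\big||X'|^2-n\big|\le4$, we have
$\E\big||sh'-rX'|^2-r^2n\big|\le C$. So at least half of the mass of $\phi_r$ lies in
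$\big||x|^2-r^2n\big|\le C$. There are at least $cd$ radii for which these shells are
disjoint. Therefore
\begin{equation}\label{eq:manyshells}
 \int\sup_{1\le r\le2}\phi_r(x)\,dx\ge cd.
\end{equation}

Let $\rho_r(y)$ be the distance from $y$ to $[-r\sqrt3,r\sqrt3]^{d-n}$, and
let $k(y)$ count the coordinates with $|y_i|>r\sqrt3$. The function
$\rho_r$ is convex and $1$-Lipschitz. Hence $\Delta\rho_r$ is a positive measure,
and outside the cube its density is $(k-1)/\rho_r$. Under $\psi_r$, the variable $k$ is binomial
with mean at least $cds$, and $\E\rho_r^2\le Cds^3$. So, with probability at
least $1/2$, both $k-1\ge cds$ and $\rho_r\le C\sqrt{ds^3}$. Thus
$\int\psi_r\,\Delta\rho_r\ge c\sqrt{d/s}=cd^{3/4}$.

For fixed $x$, the function $g=M_Kf(x,\cdot)$ is Lipschitz, tends to zero at
infinity, and dominates $\phi_r(x)\psi_r$. Integrate $(g-\eta)_+$ by parts
against $\Delta\rho_r$ and let $\eta\downarrow0$. This gives
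\[
 \int|\nabla g|\,dy\ge\int g\,\Delta\rho_r\ge cd^{3/4}\phi_r(x).
\]
Take the supremum over $r$ and use \eqref{eq:manyshells}. We obtain
$\|\nabla M_Kf\|_1\ge cd^{7/4}$.
\end{proof}

\section{Scope and further questions}\label{sec:scope}

The exponents $1/2$ and $3/4$ are sharp, but we do not determine the powers of
the logarithm. We also do not determine the exponent for the class of all
isotropic bodies. By Theorem~\ref{thm:main} it lies between $3/4$ and $1$.
Theorem~\ref{thm:master} uses no symmetry, so the value $3/4$ would follow from the
linear estimate $\Gamma_K\le d^{3/4+o(1)}$. In Proposition~\ref{prop:uncond}, symmetry
is used only in \eqref{eq:forms} and in the bound for the energy $\mathcal J$.

\end{document}
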